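\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\al}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\dl}{\delta}
\newcommand{\kk}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\vp}{\varphi}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\sG}{\mathsf G}
\newcommand{\sP}{\mathsf P}
\newcommand{\sN}{\mathsf N}
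\newcommand{\ind}{\mathbf 1}

\begin{document}

\title[Ill-posedness of the renormalized cubic NLW]
{Probabilistic ill-posedness of the renormalized cubic nonlinear wave equation before variance blowup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the cubic nonlinear wave equation on $\T^3$ with Gaussian initial data, probabilistic scaling predicts the critical regularity $-\frac34$, and variance blowup occurs at $-\frac23$. We show that well-posedness fails before either threshold is reached. For data of any regularity between $-1$ and $-\frac58$, and for \emph{every} deterministic time-dependent mass renormalization, the solutions with mollified data exhibit instantaneous norm inflation in probability, in $H^s\times H^{s-1}$ for all $s\in\R$. The cause is a divergent fourth order expectation that is spread along the light cone. It acts on low frequencies as a memory term, which no mass counterterm can cancel. We control the full nonlinear dynamics by a power counting argument in physical space, valid for Feynman diagrams of all orders.
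\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
This paper concerns the defocusing cubic nonlinear wave equation (NLW)
\begin{equation}\label{NLW}
\dt^2u-\Delta u+u^3=0
\end{equation}
on $\T^3=(\R/2\pi\Z)^3$, with the Gaussian initial data
\begin{equation}\label{data}
u_0=\sum_{n\in\Z^3}\frac{g_n}{\jb n^{\al}}e^{in\cdot x},
\qquad
u_1=\sum_{n\in\Z^3}\frac{h_n}{\jb n^{\al-1}}e^{in\cdot x}.
\end{equation}
Here $\jb n=(1+|n|^2)^{1/2}$, and the $g_n,h_n$ are standard complex Gaussians, independent apart from the relations $g_{-n}=\overline{g_n}$, $h_{-n}=\overline{h_n}$. In particular $g_0,h_0$ are standard real Gaussians. The pair $(u_0,u_1)$ lies almost surely in $\mathcal H^s=H^s\times H^{s-1}$ exactly when $s<\al-\frac32$.

For $\al>\frac32$, Burq and Tzvetkov \cite{BT} solved \eqref{NLW} globally in time. For $\al\le\frac32$ the data are not functions, and the equation has to be renormalized. Given a cutoff $\chi$ and deterministic continuous functions $\al_N:\R\to\R$, consider
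\begin{equation}\label{NLWN}
\begin{cases}
\dt^2u_N-\Delta u_N+u_N^3-\al_N(t)u_N=0,\\
(u_N,\dt u_N)|_{t=0}=\chi(-i\nabla/N)(u_0,u_1).
\end{cases}
\end{equation}
For each $N$ the data are smooth, and the energy inequality gives a unique global solution. The basic question is whether $\al_N$ can be chosen so that these solutions converge. The following answer was the starting point of this work.

\begin{maintheorem}[Oh, Pocovnicu, and Tzvetkov \cite{OPT}]\label{THM:1}
Let $\frac54<\al\le\frac32$ and $s<\al-\frac32$, and let $\chi$ be the indicator function of the unit ball. There are constants $\al_N\to\infty$ and a random time $T>0$ such that $u_N$ converges almost surely in $C([-T,T];H^s(\T^3))$.
\end{maintheorem}

Mollified data are discussed in \cite[Remark 1.1]{OPT}. The goal set in \cite{OPT} was $\al=1$, the regularity of the Gibbs measure. After work on related models by Bringmann \cite{Bring} and by Oh, Wang, and Zine \cite{OWZ}, this regularity was reached by Bringmann, Deng, Nahmod, and Yue \cite{BDNY}, who work with a frequency-truncated nonlinearity.

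This leaves the question of where the theory ends. Deng, Nahmod, and Yue \cite{DNY2} computed two thresholds. Probabilistic scaling, which tests interactions among high frequencies, gives $s=-\frac34$, that is $\al=\frac34$. Interactions of high frequencies with a low-frequency output give $s=-\frac23$, that is $\al=\frac56$. There the variance of the second Picard iterate blows up. For parabolic equations, subcriticality and the absence of variance blowup are essentially sufficient for a renormalized local theory \cite{CH,BCCH}. For Schr\"odinger equations with odd power nonlinearities, the whole subcritical range is well-posed \cite{DNY1}. The thresholds in \cite{DNY2} are offered only as a guide, but these results make it natural to expect that \eqref{NLWN} can be made to converge for all $\al>\frac56$.

We show that this is false.

\begin{maintheorem}\label{THM:2}
Let $\frac12<\al<\frac78$, and let $\chi$ be a real radial Schwartz function with $\chi(0)=1$. Let $\{\al_N\}$ be any sequence of deterministic continuous functions, and let $u_N$ solve \eqref{NLWN}. If $T_N\,N^{(7-8\al)/3}\to\infty$, then
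\[
\sup_{0\le t\le T_N}\bigg|\int_{\T^3}\dt u_N(t,x)\,dx\bigg|\longrightarrow\infty\qquad\text{in probability.}
\]
\end{maintheorem}

At $t=0$ the integral equals $(2\pi)^3h_0$ for every $N$, and we may take $T_N\to0$. Thus, for every $s\in\R$ and every random time $T>0$,
\[
\|(u_N,\dt u_N)\|_{C([0,T];\mathcal H^s)}\longrightarrow\infty\qquad\text{in probability.}
\]
In particular, no subsequence converges in this space on an event of positive probability, and for deterministic $T$ no subsequence converges in law. For $\frac56<\al<\frac78$, this happens although the problem is subcritical and lies above the variance blowup threshold.

\begin{remark}
Earlier negative results for random wave equations are of a different kind. Some prove the divergence of an explicit stochastic term \cite{OO,Deya}. Others omit the renormalization \cite[Theorem 4]{OPT} or use exceptional data \cite{ST}. Li, Li, Liu, Oh, and Tzvetkov \cite{LLLOT} showed for the quadratic equation on $\T^2$ that, beyond variance blowup, data of vanishing amplitude produce a nontrivial limit in law. Oh and Tzvetkov \cite{OT} interpret this as probabilistic ill-posedness. The divergence behind Theorem~\ref{THM:2} is that of an expectation, and its point is that this expectation is not local.

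The closest precedent we know is in physics. Epelbaum, Gelis, and Wu \cite{EGW} found nonlocal ultraviolet divergences in the perturbation theory of the classical $\phi^4$ field with vacuum fluctuations, which corresponds to $\al=\frac12$.
\end{remark}

\begin{remark}
Theorem \ref{THM:2} is a statement about the pair $(u_N,\dt u_N)$. It does not exclude convergence of $u_N$ alone, for instance to zero as a space-time distribution. We do not treat sharp cutoffs, counterterms other than a mass, or the range $\al\ge\frac78$.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{THM:2}}
We first explain the exponent $\frac78$ informally. Let $C_0$ be the covariance of the free wave and $G_0$ the Kirchhoff kernel. After Wick ordering, the first averaged correction to the linearized equation is convolution with $18\,C_0^2G_0$. Within distance $N^{-1}$ of the light cone, $C_0^2$ has size $N^{4-4\al}$. However, the leading part of $C_0$ vanishes exactly on the cone, where $G_0$ is supported. This is a physical space form of the sine cancellation of \cite{GKO,Bring,BDNY}. As a result, $C_0^2G_0$ diverges only at the tip of the cone, and a mass counterterm of size $N^{4-4\al}$ removes the divergence.

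What remains after this subtraction changes the propagator. It adds to $G_0$ a \emph{negative} tail of height $N^{4-4\al}$, in a layer of width $N^{-1}$ inside the cone. In this layer $C_0^2$ does not vanish. The next correction therefore has size
\[
N^{4-4\al}\cdot N^{4-4\al}\cdot N^{-1}=N^{7-8\al}
\]
along the entire cone. With the best choice of mass, the linear response $v$ of the spatial mean satisfies approximately
\[
v''(t)=A_0N^{7-8\al}\int_0^t\big(v(t)-v(s)\big)\,ds,\qquad A_0>0.
\]
So $v'$ solves an Airy equation and grows on the time scale $N^{-(7-8\al)/3}$.

To prove the theorem we must show that nothing else in the nonlinear dynamics cancels this effect. We rescale this time to order one and absorb all averaged corrections, together with the unknown function $\al_N$, into a deterministic linear operator $\cL$. In the expansion around $\cL$, every further order gains a fixed power of $N$. An expansion of high finite order then approximates the true solution, and its dependence on $g_0$ and $h_0$ is governed by $\cL$.

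Resumming a propagator is a classical device; see Wyld \cite{Wyld}. The decomposition into clusters is that of Weinberg and Hepp \cite{Wei,Hepp}. Inverting the linearized operator by its own truncated expansion follows Deng and Hani \cite{DH}. The additional ingredient here is the treatment of the light cone singularities, which reduces every diagram to a power counting problem in the spatial variables.

\subsection{Organization of the paper}
Section \ref{SEC:2} fixes notation and collects tools. Section \ref{SEC:3} computes the memory term, and Section \ref{SEC:4} treats the linear equations that we need. Section \ref{SEC:5} estimates the diagrams and constructs $\cL$. Theorem \ref{THM:2} is proved in Section \ref{SEC:6}.

\section{Tools from deterministic and stochastic analysis}\label{SEC:2}

\subsection{Rescaling and notation}
Fix $\ld\ge1$. It will tend to infinity only in the last line of the proof. Set
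\begin{equation}\label{scales}
\tau=\ld^{4/3}N^{-(7-8\al)/3},\qquad \Ld=N\tau=\ld^{4/3}N^{(8\al-4)/3},
\qquad\text{so that}\quad \tau^{2\al-1}=\ld\Ld^{2\al-7/4}.
\end{equation}
We always take $N$ large, so that $N^{-1}\le\tau\ll1$. With $\Box=\dt^2-\Delta$, the function $U(t,x)=\tau u_N(\tau t,\tau x)$ solves
\begin{equation}\label{U}
\Box U+U^3-\tau^2\al_N(\tau t)U=0
\end{equation}
on the torus of side $2\pi/\tau$, whose frequencies are $k=\tau n$. We study it for $0\le t\le1$. Points of this torus are represented in the fundamental cube centered at $0$, and $\fint$ denotes an average. We write $r=|x|$ and $|x|_*=\min(|x|,1)$. Put
\[
\kk=\min\big(10^{-3},\tfrac74-2\al\big),\qquad \g=\tfrac14+\kk\le 2-2\al,\qquad \dl=\tfrac\kk6 .
\]
Fix an integer $J=J(\al)\geq2$ with $\Ld^{-\dl J}\le N^{-60}$. Implicit constants may depend on $\al,\chi,\ld,J$, but never on $N$ or $\al_N$.

It is convenient to have finitely many Fourier modes. Let $\widetilde\chi(\zeta)=\chi(\zeta)\chi_1(\zeta/N)$, where $\chi_1\in C_c^\infty$ is real, radial, and equal to $1$ near $0$. The functions $\widetilde\chi$ converge to $\chi$ in the Schwartz class. We expand using $\widetilde\chi$ and restore the difference in Section \ref{SEC:6}.

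\subsection{Integrals over light cones}
Let $\cC=\{|x|\le t\le1\}$. All retarded kernels are restricted to $t\le1$. Define
\[
G_0=\frac{\dl_0(t-r)}{4\pi r},\qquad
\sG=\int G_0(t-s,x)\,\nu(ds)=G_0+\frac{(t-r)^{-2\g}}{4\pi r}\ind_\cC,
\]
where $\dl_0$ is the Dirac mass and $\nu=\dl_0+s^{-2\g}\ind_{(0,1)}ds$. Let $\check\sG$ be the reflection of $\sG$ through the origin.

\begin{lemma}\label{LEM:cone}
\textup{(i)} Let $a\ne b$ in $\R^3$, $c\in\R$, $0\le q<1$, and $\xi(x)=\big|c-|x-a|\big|-|x-b|$. Suppose that $E$ lies in a ball of radius $O(d)$ and that $|x-a|\sim r_a$, $|x-b|\sim r_b$ on $E$. Then, uniformly in $c$,
\[
\int_E|\xi|^{-q}dx\les d^3\Big(\frac{d^2|a-b|}{r_ar_b}\Big)^{-q}.
\]
\textup{(ii)} We have $G_0*G_0=\frac1{8\pi}\ind_\cC$, and
\[
\sG*\sG\les1,\qquad \sG*\check\sG\les r^{-1}\ind_{r\le2},\qquad
\sG*\big(r^{-1}\big||t|-r\big|^{-\g}\big)\les r^{-\g}.
\]
\end{lemma}

\begin{proof}
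Use the coordinates $\rho_a=|x-a|$ and $\rho_b=|x-b|$. After integrating out the angle,
\[
\frac{dx}{\rho_a\rho_b}=\frac{2\pi}{|a-b|}\,d\rho_a\,d\rho_b,\qquad |\rho_a-\rho_b|\le|a-b|\le\rho_a+\rho_b .
\]
Hence $|E\cap\{|\xi|\le\eta\}|\les\min(d^3,\,\eta\, d\,r_ar_b/|a-b|)$, which gives (i).

Under the displayed measure, $\rho_a+\rho_b$ has density $2\pi$ on $[|a-b|,\infty)$. On $\{\rho_a\le1\}$, the variable $\rho_a-\rho_b$ has density $O(|a-b|^{-1})$. For fixed $\rho_a$ we have $\int|\xi|^{-\g}d\rho_b\les|a-b|^{1-\g}$. This proves (ii) for $G_0$. The bounds are uniform in time, so they pass to $\sG$.
\end{proof}

For a positive measure $\sP$ on $\cC$, set
\[
\|\sP\|_*=\sup_{x}\,|x|_*^{\g}\int|x-y|_*^{-\g}\,\sP(dy_0\,dy).
\]
This quantity bounds the total mass $|\sP|$, and it equals $1$ for the Dirac mass at the origin. By separating the region $|x-y|<|x|_*/2$, we see that
\begin{equation}\label{crit}
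\|\sP\|_*\les a\quad\text{if $|\sP|\le a$ and the spatial marginal of $\sP$ has density at most $a|y|^{-3}$.}
\end{equation}
We say that an operator $Q$ is \emph{dominated} by $\sP$ if
\[
Qf(t,x)=\int_{y_0\le t}f(t-y_0,x-y)\,q(t;dy_0\,dy)
\]
for real measures $q(t;\cdot)$, measurable in $t$, with $|q(t;\cdot)|\le\sP$. Such an operator acts on each Fourier mode separately. We write $Q_k$ for its action on the mode $k$.

\subsection{Three classical inequalities}
Let $P$ be a polynomial of degree $m$ in independent standard real Gaussians, and let $g$ be one of them. We use the Wiener chaos estimate \cite[Theorem I.22]{Simon} and the Gaussian Poincar\'e inequality:
\begin{equation}\label{gauss}
\|P\|_{L^4(\Omega)}\le3^{m/2}\|P\|_{L^2(\Omega)},\qquad
\|P-\E_gP\|_{L^2(\Omega)}\le\|\partial_gP\|_{L^2(\Omega)}.
\end{equation}
Here $\E_g$ integrates in $g$ only. We also use the Carleson--Hunt theorem on the line \cite[Chapter 6]{Gra}: for $M\in L^2(0,1)$,
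\begin{equation}\label{carl}
\beta_M(\rho):=\sup_{0\le t'\le t\le1}\bigg|\int_{t'}^tM(s)e^{-2i\rho s}ds\bigg|
\quad\text{satisfies}\quad\|\beta_M\|_{L^2(\R)}\les\|M\|_{L^2}.
\end{equation}

\section{On the free covariance and the memory term}\label{SEC:3}

The main part of the rescaled covariance will be
\begin{equation}\label{C0}
C_0(t,x)=\int_{\R^3}a(k)\cos(t|k|)e^{ik\cdot x}dk,\qquad
a(k)=\frac{\tau^{2\al-1}\widetilde\chi(k/\Ld)^2}{|k|^{2\al}}\les\Ld^{-\kk}|k|^{\g-2}.
\end{equation}
Polar coordinates and \eqref{scales} give
\begin{equation}\label{Cf}
C_0(t,x)=\frac{2\pi\ld\Ld^{1/4}}{r}\big[f(\Ld(t+r))-f(\Ld(t-r))\big],\qquad
f(\sigma)=\int_0^\infty\rho^{1-2\al}\widetilde\chi(\rho)^2\sin(\rho\sigma)\,d\rho .
\end{equation}

\begin{lemma}\label{LEM:C0}
We have
\begin{align}
|C_0(t,x)|&\les\Ld^{1/4}(|t|+r)^{-1}\big(1+\Ld\big||t|-r\big|\big)^{-\g},\label{Ca}\\
|C_0(r,x)|&\les\Ld^{5/4}(1+\Ld r)^{-1-\g},\label{Cb}\\
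\int_\R|C_0(t,x)|^i\,dt&\les\Ld^{-i\kk}\,r^{1-i-i\g},\qquad i=1,2,3.\label{Cc}
\end{align}
\end{lemma}

\begin{proof}
The function $f$ is odd. Splitting its integral at $\rho=|\sigma|^{-1}$ and integrating by parts gives $|f^{(i)}(\sigma)|\les\jb\sigma^{-(2-2\al)-i}\le\jb\sigma^{-\g-i}$ for $i=0,1$. This proves \eqref{Ca} directly when $r\ge|t|/2$, and by the mean value theorem otherwise. Since $f(0)=0$, we get \eqref{Cb}. Finally \eqref{Cc} follows from \eqref{Ca}, because $3\g<1$.
\end{proof}

Define a positive measure $\mu$ on $\cC$, and kernels $S,D,K$, by
\[
\mu=18\,C_0^2G_0,\qquad S=\mu-|\mu|\dl_{0},\qquad D=G_0*S*G_0,\qquad K=18\,C_0^2D .
\]
We use the same letters for the corresponding convolution operators. They act on functions extended by zero to negative times. For a function of time we write
\[
\|\vp\|_k=\|\vp\|_{L^\infty}+\jb k^{-1}\|\vp'\|_{L^\infty}.
\]

\begin{proposition}\label{PROP:K}
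\textup{(i)} The operator $S_k$ depends only on $|k|$, and
\[
\|S_k\vp\|_{L^1(0,1)}\les\jb k\, b_0(|k|)\,\|\vp\|_k,\qquad
b_0(\rho):=\jb\rho^{-1}\Ld^{1/2}\min(1,\jb\rho/\Ld)^{2\g}.
\]
Moreover $b_0\les\Ld^{-2\kk}$ and $\|b_0\|_{L^2(0,\infty)}\les1$.

\textup{(ii)} The kernels $D$ and $K$ are supported in $\cC$. With $s=t-r$, they satisfy
\[
|D|\les s^{-2\g},\qquad |K|\les t^{-2}\Ld(1+\Ld s)^{-4\g}.
\]

\textup{(iii)} The integrals $\int|K(t,x)|dx$ are bounded uniformly in $t$ and $N$. There is $A_0=A_0(\al,\chi)>0$ such that, for each $t\in(0,1]$,
\[
\lim_{N\to\infty}\int K(t,x)\,dx=-A,\qquad A:=A_0\ld^4 .
\]
\end{proposition}

\begin{proof}
By \eqref{Cf},
\[
\Phi(\rho):=\mu\{y_0>\rho\}=72\pi^2\ld^2\Ld^{1/2}\int_\rho^1f(2\Ld s)^2\,\frac{ds}s\les\Ld^{1/2}(1+\Ld\rho)^{-2\g}.
\]
We have
\[
S_k\vp(t)=\int_{y_0\le t}\big(\vp(t-y_0)e^{-ik\cdot y}-\vp(t)\big)d\mu-\Phi(t)\vp(t).
\]
The first term is $O\big(\|\vp\|_k\,\jb k\int_0^{1/\jb k}\Phi\big)$, and $\int_0^1\Phi\les\Ld^{1/2-2\g}$. This gives the bound in (i). The $L^2$ bound on $b_0$ holds because $4\g>1$.

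Let $(t,x)\in\cC$ and $|\omega|=1$. The point $(t-\rho,x-\rho\omega)$ lies in $\cC$ exactly when $\rho\le(t^2-r^2)/(2(t-x\cdot\omega))$. Since $G_0*G_0=\frac1{8\pi}\ind_\cC$, it follows that
\begin{equation}\label{D}
D(t,x)=-\frac{\ind_\cC}{8\pi}\fint_{\mathbb S^2}\Phi\Big(\frac{t^2-r^2}{2(t-x\cdot\omega)}\Big)d\omega .
\end{equation}
The argument of $\Phi$ is at least $s/2$. Together with \eqref{Ca}, this proves (ii) and the first claim in (iii).

Now substitute $r=t-\sigma/\Ld$ in $\int K\,dx$, and use \eqref{Cf} and \eqref{D}. The integrand is $O((1+\sigma)^{-4\g})$, so dominated convergence applies. Let $f_\infty$ be defined as $f$, with $\chi$ in place of $\widetilde\chi$. The limit is $-A_0\ld^4$, where
\[
A_0=18\pi^2\int_0^\infty\!\!\int_{-1}^1f_\infty(\sigma)^2\,\Phi_\infty\Big(\frac\sigma{1-u}\Big)du\,d\sigma,\qquad
\Phi_\infty(\sigma)=72\pi^2\int_\sigma^\infty f_\infty(2s)^2\,\frac{ds}s .
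\]
Since $f_\infty'(0)>0$, we have $A_0>0$.
\end{proof}

\section{On the modified linear evolution}\label{SEC:4}

Let $c_0>0$ be a small absolute constant, and let $R\ge1$. We call a pair $(M,Q)$ \emph{admissible} if
\begin{itemize}
\item $M$ is a real Lipschitz function on $[0,1]$ with $M(0)=0$ and $|M|\le c_0$;
\item $Q$ is dominated by a measure $\sP$ with $\|\sP\|_*\le R$.
\end{itemize}
No estimate below depends on the Lipschitz constant of $M$. This is what allows arbitrary counterterms. Until $R$ is fixed, dependence on it is shown by a subscript. Set
\[
\cL=\Box+M'(t)-S-Q .
\]
Let $G$ be the inverse of $\cL$ with zero initial data. Denote its kernel by $G(t,t',x)$ and its symbol by $G_k(t,t')$. Let $\vp_{0,k}$ and $\vp_{1,k}$ solve $\cL_k\vp=0$ with data $(1,0)$ and $(0,1)$ at $t=0$. The linear solution with the rescaled random data is
\begin{equation}\label{z}
z(t,x)=\tau\sum_{k=\tau n}\frac{\widetilde\chi(n/N)}{\jb n^\al}\big(g_n\vp_{0,k}(t)+\tau\jb n h_n\vp_{1,k}(t)\big)e^{ik\cdot x}.
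\end{equation}
Its covariance is $C(t,t',x)=\E[z(t,x)z(t',0)]$. Below, translation-invariant kernels are evaluated at $(t-t',x)$.

\begin{proposition}\label{PROP:lin}
For every admissible pair,
\begin{gather}
\|\vp_{0,k}\|_k+\jb k\|\vp_{1,k}\|_k+\jb k\|G_k(\cdot,t')\|_k\les_R1,\label{La}\\
G=G_0+D+\big(O(r^{-1})+O_R(1)\big)\ind_\cC,\label{Lb}\\
C=C_0+O\big(\Ld^{-\kk}|x|_*^{-\g-1/2}\big)+O_R\big(\Ld^{-\kk}|x|_*^{-\g}\big).\label{Lc}
\end{gather}
In particular $|G|\les_R\sG$.
\end{proposition}

\begin{proof}
We add the terms $M'$, $S$, and $Q$ one at a time.

\smallskip\noindent\emph{Step 1: the operator $\Box+M'$.}
Denote its inverse by $G^M$. In one space dimension, the fundamental solution is $\frac12H\ind_{|x|<t-t'}$. In the variables $\xi_\pm=(t-t'\pm x)/2$, the function $H$ satisfies
\[
\partial_+\partial_-H=-M'(t'+\xi_++\xi_-)H,\qquad H=1\ \text{ on }\ \xi_+\xi_-=0.
\]
Integrating by parts gives
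\[
\partial_+H=-\big[MH\big]_0^{\xi_-}+\int_0^{\xi_-}M\,\partial_-H ,
\]
and likewise with the signs exchanged. Thus $\|\nabla H\|_\infty\les c_0(1+\|\nabla H\|_\infty)$, and so $\|\nabla H\|_\infty\les1$. The three-dimensional kernel is obtained from the one-dimensional kernel by applying $-(2\pi r)^{-1}\partial_r$. Hence
\begin{equation}\label{GM}
G^M=G_0+O(r^{-1})\ind_\cC .
\end{equation}

Next let $\rho=|k|$ and $b(\rho)=\beta_M(\rho)+\jb\rho^{-1}+b_0(\rho)$. By \eqref{carl}, $b$ is bounded in $L^2\cap L^\infty(0,\infty)$. Let $\vp$ be a real solution of $\vp''+\rho^2\vp+M'\vp=0$, and put $p=\vp'+M\vp$. Then
\begin{equation}\label{sys}
\vp'=p-M\vp,\qquad p'=-\rho^2\vp+Mp-M^2\vp .
\end{equation}
For $\rho\ge1$, the function $Z=e^{-i\rho t}(p+i\rho\vp)$ satisfies $Z'=Me^{-2i\rho t}\overline Z+O(\rho^{-1}|Z|)$. Gronwall's inequality and one integration by parts give $|Z(t)-Z(t')|\les b(\rho)|Z(t')|$. Consequently, $\vp$ differs from the free solution with the same data at $t'$ by
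\begin{equation}\label{close}
O\big(b(\rho)\big)\big(|\vp(t')|+\jb\rho^{-1}|\vp'(t')|\big)\quad\text{in the norm }\|\cdot\|_k .
\end{equation}
For $\rho\le1$ this follows directly from \eqref{sys}, since then $b\gtrsim1$.

\smallskip\noindent\emph{Step 2: the operator $\Box+M'-S$.}
We mark the associated objects by $\flat$. By Proposition \ref{PROP:K}(i), $G^M_kS_k$ has norm $O(b_0)=o(1)$ with respect to $\|\cdot\|_k$. The Neumann series and \eqref{close} give \eqref{La} for the $\flat$ objects, together with
\begin{gather}
\vp^\flat_{0,k}=\cos(\rho t)+O(b),\qquad \vp^\flat_{1,k}=\rho^{-1}\sin(\rho t)+O(b/\jb\rho),\label{flat}\\
G^\flat_k=G^M_k+(G_0SG_0)_k+O(b^2/\jb\rho).\notag
\end{gather}
These functions are defined for all $k\in\R^3$ and are radial. Since $S$ is supported in $\cC$, propagation has speed at most one. The inverse Fourier transform of the last error term is $O(r^{-1}\int b^2d\rho)=O(r^{-1})$. With \eqref{GM}, this yields
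\[
G^\flat=G_0+D+O(r^{-1})\ind_\cC,\qquad |G^\flat|\les\sG .
\]

To compute $C^\flat$, apply Poisson summation to the covariances of $z(0)$ and $\dt z(0)$. The functions $\widetilde\chi(\zeta/N)^2\jb\zeta^{-2\al}$ and $\widetilde\chi(\zeta/N)^2\jb\zeta^{2-2\al}$ are symbols, uniformly in $N$. Their Fourier transforms are therefore uniformly smooth and rapidly decreasing away from the origin. So, within distance $3$ of the fundamental cube, the nonzero translates contribute $O(\tau^2)$, as do all their derivatives. Evolving in time convolves them with distributions that are supported in $|x|\le2$ and have bounded Fourier transforms. Hence
\[
C^\flat=\int_{\R^3}\widetilde a(k)\big[\vp_{0,k}^\flat(t)\vp_{0,k}^\flat(t')+(\tau^2+\rho^2)\vp_{1,k}^\flat(t)\vp_{1,k}^\flat(t')\big]e^{ik\cdot x}dk+O(\tau^2),
\]
where $\widetilde a=\tau^{2\al-1}(\tau^2+\rho^2)^{-\al}\widetilde\chi(k/\Ld)^2$. Since $\al>\frac12$, we have $\|\widetilde a-a\|_{L^1}\les\tau^2$. Also $\tau^2\les\Ld^{-\kk}$ by \eqref{scales}. By \eqref{flat}, the bracket is $\cos(\rho(t-t'))+O(b)$. From \eqref{C0} and the Cauchy--Schwarz inequality we obtain
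\[
|C^\flat-C_0|\les\Ld^{-\kk}\int_0^\infty\rho^\g\, b(\rho)\min\Big(1,\frac1{\rho r}\Big)d\rho+\Ld^{-\kk}\les\Ld^{-\kk}|x|_*^{-\g-1/2}.
\]

\smallskip\noindent\emph{Step 3: the operator $\cL$.}
Each $Q_k$ is causal and has norm at most $R$ on $L^\infty$, so \eqref{La} follows from Gronwall's inequality. The time marginal of $\sG$ has bounded density, and $\sG*\sG\les1$. Hence, for $j\ge1$, the kernel of $G^\flat(QG^\flat)^j$ is bounded by $O(R)^j/(j-1)!$. Summing over $j$ gives \eqref{Lb}.

Finally, $z=z^\flat+GQz^\flat$. By Lemma \ref{LEM:cone}(ii) and Step 2, $\sG*|C^\flat|\les\Ld^{-\kk}|x|_*^{-\g}$. Up to a factor $O_R(1)$, this bound is preserved by convolution with $\sP$, with $\sG$, and with their reflections. This proves \eqref{Lc}.
\end{proof}

\section{On the higher order stochastic terms}\label{SEC:5}

\subsection{Diagrams and power counting}
A \emph{diagram} consists of one or two rooted ternary trees and a partial pairing of their leaves. The word \emph{vertex} always means a branching point. Each vertex has one outgoing half-line and three ordered incoming half-lines, which we call \emph{slots}. The outgoing half-line of a non-root vertex is joined to a slot of its parent by a \emph{propagator}. The remaining slots are the leaves. Paired leaves are joined by a \emph{covariance line}, and unpaired leaves are called \emph{free}.

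For a nonempty set $B$ of vertices, let $\partial B$ be the set of half-lines at $B$ that are not joined to a vertex of $B$. The number $|\partial B|$ is even, and $\partial B$ contains at least one outgoing half-line. A diagram is \emph{irreducible} if $|\partial B|\ge4$ for every proper subset $B$.

In this subsection each vertex $v$ has a position $X_v=(t_v,x_v)$, and each line carries a majorant, evaluated at the difference of the positions of its ends. A propagator carries $\sG$. A covariance line is of one of two types:
\begin{itemize}
\item \emph{singular}, with weight $1$ and majorant $|C_0|$;
\item \emph{regular}, with some weight $m\ge1$ and majorant $\Ld^{-\dl m}|x|_*^{-4/5}$.
\end{itemize}

\begin{proposition}\label{PROP:pc}
Consider an irreducible diagram with $n$ vertices and total weight $m$. The constants below may depend on $n$.

\textup{(i)} Suppose that $n\ge3$, that there is one root, and that there is one free leaf, at a non-root vertex $v_*$. Fix the root at the origin. Let $\sP$ be the image under $-X_{v_*}$ of the product of the majorants, viewed as a measure on the other positions. Then $\|\sP\|_*\les\Ld^{-\dl m}$.

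\textup{(ii)} Suppose that there are two roots, and either no free leaf or one in each tree. Fix the roots at the origin and at $(t,x)$. Let $\sN(t,x)$ be the integral of the product of the majorants over the other positions. Then
\[
\int_{-1}^1\sN(t,x)\,dt\les\Ld^{-\dl m}|x|_*^{-2.7}.
\]
The only exception is the diagram of two vertices joined by three singular lines, for which the bound is $\Ld^{-3\kk}|x|_*^{-2-3\g}$.
\end{proposition}

\begin{proof}
For two vertices joined by three covariance lines, (ii) follows from \eqref{Cc}. We exclude this case from now on. By irreducibility, there are then no loops, and two vertices are joined by at most two lines, counting propagators.

In (ii) we may assume $|x|\le5n$. Indeed, if $|x|>5n$, then each singular line between the two trees is $O(\Ld^{-\kk})$. The integral is then bounded by the one with $|x|=1$ in which all lines between the trees are declared regular. In (i) we fix $\bar x$ and insert the factor $|\bar x|_*^\g\,|\bar x+x_{v_*}|_*^{-\g}$.

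\smallskip\noindent\emph{Step 1: sectors.}
For each level $\ell\ge0$, link two vertices if their spatial distance is at most $7n2^{-\ell}$. The connected components are the \emph{clusters} at level $\ell$. At level $0$ there is one cluster, and for almost every configuration the clusters are eventually single points. A \emph{sector} is the set of configurations with a given sequence of partitions. On a sector,
\[
|x_u-x_v|\sim r_{uv}:=2^{-\ell(u,v)},
\]
where $\ell(u,v)$ is the last level at which $u$ and $v$ share a cluster. We keep only these constraints.

Order the vertices so that children precede parents and the roots come last, the root at the origin being the very last. Let $d_v$ be the minimum of $r_{uv}$ over the vertices $u$ after $v$. Assign each covariance line to its earlier end.

To each covariance line $e$ we attach an exponent $\g_e$. It is $0$ for regular lines and $\g$ for singular lines, with one exception. If three singular lines are assigned to $v$ and two of them go to the same vertex, then the third has $\g_e=\frac14-\frac32\kk$. By \eqref{Ca}, a singular line is bounded by a constant times
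\[
\Ld^{1/4-\g_e}\,r^{-1}\big||t|-r\big|^{-\g_e}.
\]
An exceptional triple carries the factor $\Ld^{-\kk/2}=\Ld^{-3\dl}$. So the powers of $\Ld$ from all the lines multiply to at most $\Ld^{-\dl m}$. We omit them below.

\smallskip\noindent\emph{Step 2: integration.}
We integrate the vertices in the chosen order. Let $v$ be a non-root vertex with parent $p$. Then $t_v=t_p-s-|x_v-x_p|$, and the measure is $O(r_{vp}^{-1})\,\nu(ds)\,dx_v$. Given the later vertices, $x_v$ lies in a ball of radius $O(d_v)$.

At most one covariance line joins $v$ to $p$. It is $O(r_{vp}^{-1-\g_e})$ when $s=0$, by \eqref{Cb}, and $O(r_{vp}^{-1}s^{-\g})$ when $s>0$. Note that $\int_{s>0}s^{-\g}d\nu<\infty$. For the other lines assigned to $v$, we use H\"older's inequality with three equal exponents, and Lemma \ref{LEM:cone}(i) with $q=3\g_e<1$. The integral over $X_v$ is thus at most a constant times
\begin{equation}\label{vertex}
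\frac{d_v^3}{r_{vp}}\ \prod_{e=vp}r_{vp}^{-1-\g_e}\prod_{e=vy,\ y\ne p}\frac1{r_{vy}}\Big(\frac{d_v^2\,r_{py}}{r_{vp}\,r_{vy}}\Big)^{-\g_e},
\end{equation}
where the products run over the lines assigned to $v$. This bound depends only on the sector.

In (i), the vertex $v_*$ has at most two covariance lines, so the inserted factor can be included in H\"older's inequality. Its $L^3$ average over the ball is $O((d_{\max}/d_{v_*})^\g)$, where $d_{\max}=\max r_{uv}$. Indeed, the factor is bounded if $|\bar x|\gg d_{\max}$, and otherwise $|\bar x|_*\les d_{\max}$.

In (ii), we finally integrate in $t$. This gives $O(|x|^{-1})$ for each line between the roots. We also write $1\sim|x|^{-3}d_v^3$ for the root $v$ at $(t,x)$, and set aside the factor $|x|^{-3}$. Now every vertex but the last contributes $d_v^3$.

\smallskip\noindent\emph{Step 3: degrees.}
Each level $\ell\ge1$ contributes a factor $\frac12$ to $r_{uv}$ if $u$ and $v$ share a cluster. It contributes $\frac12$ to $d_v$ if $v$ is not last in its cluster. So the product of our bounds has the form $\prod_{\ell\ge1}\prod_B2^{-\deg B}$, where $B$ runs over the clusters at level $\ell$ with $|B|\ge2$.

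Suppose that $\partial B$ consists of $o$ outgoing half-lines and $i$ slots, and that $B$ has $c$ internal covariance lines. There are $|B|-o$ internal propagators, so counting slots gives $c=|B|+\frac{o-i}2$. Moreover,
\[
\deg B=3(|B|-1)-(|B|-o)-c-\text{loss}.
\]
The loss comes from the exponents $\g_e$ and from the inserted factor. We read it off from \eqref{vertex}. Let $e=vy$ be assigned to a non-root vertex $v$ with parent $p$.
\begin{itemize}
\item[(a)] If $v,y\in B$, the line loses $\g_e$.
\item[(b)] If $v\in B$ and $y\notin B$, the slot at $v$ loses nothing when $v$ is last in $B$. Otherwise it loses $\g_e$ if $p\in B$, and $2\g_e$ at most if $p\notin B$.
\item[(c)] If $y\in B$ and $v\notin B$, the slot at $y$ loses $\g_e$ when $p\in B\setminus\{y\}$, and nothing otherwise.
\item[(d)] In (i), the free leaf loses $\g$ if $v_*\in B$, $v_*$ is not last in $B$, and $B$ is not the whole diagram.
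\end{itemize}
There are no other losses. Each slot in $\partial B$ loses at most $2\g$, and hence
\begin{equation}\label{deg}
\deg B\ge(1-\g)\Big(|B|+\frac o2\Big)-3+\frac{1-3\g}2\,i .
\end{equation}
Suppose that every non-root vertex of $B$, other than the last, has its parent in $B$. This holds in particular when $o=1$. Then each slot loses at most $\g$, and we may replace $\frac{1-3\g}2$ by $\frac{1-\g}2$. We call this the improved form of \eqref{deg}.

\smallskip\noindent\emph{Step 4: positivity.}
We claim that
\begin{equation}\label{claim}
\deg B\ge\kk,\qquad\text{and}\qquad \deg B\ge0.35\ \text{ if $B$ contains two roots.}
\end{equation}
Recall that $\g\le0.251$. If $|B|\ge4$, or if $|B|=o=3$, then \eqref{deg} gives $\deg B\ge0.37$.

Let $|B|=3$ and $|\partial B|\ge4$. If $o=1$, then $i\ge3$, and the improved form gives $\deg B\ge0.74$. If $o=2$, then $i\ge2$, and \eqref{deg} gives $\deg B\ge0.24$. If in addition $B$ contains two roots, the improved form applies and gives $0.74$.

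Let $|B|=3$ and $|\partial B|=2$, so that $B$ is the whole diagram. In (i) we have $c=3$ and $\deg B\ge1-3\g$. In (ii) we have $c=4$. Three of these lines are assigned to the non-root vertex, and the fourth joins the roots. Again $\deg B\ge1-3\g$. However, the time integral of the fourth line is $O(|x|^{-4/5})$ by \eqref{Cc}. Using this in Step 2 raises the degree to $\frac65-3\g>0.44$.

Let $|B|=2$. If $B$ consists of two roots, then $c\le2$ and only (c) occurs. Thus $\deg B\ge(3-c)(1-2\g)>0.49$. In the remaining cases, note that a slot of $\partial B$ at the last vertex can lose only through (c). This requires a slot of $\partial B$ at the first vertex to carry a propagator, and such a slot loses nothing. We obtain
\[
\begin{array}{c|ccccc}
(o,c)&(1,0)&(1,1)&(2,0)&(2,1)&(2,2)\\ \hline
\deg B\ge&2-5\g&1-3\g&3-9\g&2-7\g&\min(1-3\g,\ 1-\g_{e_1}-\g_{e_2}-2\g_{e_3})
\end{array}
\]
In the last column, $e_1,e_2$ are the internal lines. The second entry occurs only if a third line $e_3$ is assigned to the first vertex. If one of the three lines is regular, this entry is at least $1-3\g$. Otherwise they form an exceptional triple, and it equals $\kk$. This proves \eqref{claim}.

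\smallskip\noindent\emph{Step 5: summation.}
The partition changes at most $n-1$ times. So there are $O((1+L)^n)$ sectors whose last nontrivial level is $L$. In (i), the sum over sectors is $O\big(\sum_L(1+L)^n2^{-\kk L}\big)=O(1)$. In (ii), the roots share a cluster up to a level $\ell_0$ with $2^{-\ell_0}\sim|x|$. The sum is then at most a constant times
\[
|x|^{-3}\sum_{L\ge\ell_0}(1+L)^n\,2^{-0.35\ell_0-\kk(L-\ell_0)}\les|x|^{-2.7}.\qedhere
\]
\end{proof}

\subsection{The renormalized expansion}
Fix an admissible pair. We now evaluate diagrams with $G$ on the propagators, $C$ on the covariance lines, and a factor $-1$ at each vertex. Non-root vertices are integrated over the torus and over $0\le t\le1$.

An \emph{insertion} is a set $B$ of vertices such that $\partial B$ consists of one outgoing half-line and one slot. It is then a subtree. It is \emph{minimal} if it contains no smaller insertion. Taken by itself, an insertion is a diagram with one root and one free leaf. Its value is a deterministic operator, which acts on a function placed at that leaf.

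For $1\le j\le J$, let $\Sigma_j$ be the sum of the values of all minimal insertions with $j$ vertices. Set $\Sigma_j=0$ for $j>J$. Insertions whose free leaf is at the root act by multiplication by a function of time. We collect them in $-\theta$ and write
\[
\Sigma=\sum_{j}\Sigma_j=\Pi-\theta(t).
\]
Define $U_0=z$ and $\cT_0=\mathrm{Id}$, and for $1\le j\le J$,
\begin{equation}\label{rec}
U_j=-G\Big(\sum_{a+b+c=j-1}U_aU_bU_c+\sum_{i=1}^j\Sigma_iU_{j-i}\Big),\qquad
\cT_j=-G\sum_{i=1}^jW_i\cT_{j-i}.
\end{equation}
Here $W_i=3\sum_{a+b=i-1}U_aU_b+\Sigma_i$, with $U_a=0$ for $a>J$. Thus $\cT_j\vp$ is the derivative of $U_j$ with respect to $z$ in the direction $\vp$.

\begin{lemma}\label{LEM:cancel}
Let $1\le j\le J$. The two-point function of $\cL U_j$ is the sum of all diagrams that have two trees of $j$ vertices each, no free leaf, and no insertion. For deterministic $\vp$, the same holds for $\cL\cT_j\vp$, except that each tree has one free leaf, carrying $\vp$ or $\overline\vp$.
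\end{lemma}

\begin{proof}
Suppose that two insertions $B,B'$ meet. Then $B\cap B'$ is a subtree, and
\[
|\partial(B\cap B')|\le|\partial B|+|\partial B'|-|\partial(B\cup B')|\le2 .
\]
So $B\cap B'$ is an insertion. Hence distinct minimal insertions are disjoint.

Now expand \eqref{rec}, apply Wick's formula, and write out each $\Sigma_i$. We obtain every diagram together with every subset $\mathcal I$ of its minimal insertions, namely those that came from a $\Sigma_i$. This term carries the sign $(-1)^{|\mathcal I|}$. The sum over $\mathcal I$ vanishes unless the diagram has no insertion.
\end{proof}

We next reduce the diagrams of Lemma \ref{LEM:cancel}, and the minimal insertions, to irreducible diagrams. In any of them, a proper subset $B$ with $|\partial B|=2$ is not an insertion, so it has two outgoing half-lines. It therefore consists of two complete subtrees whose leaves are paired among themselves. It contains no root. This is clear if each tree has a free leaf, and otherwise the complement of $B$ would be an insertion.

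Choose such a set $B$ that is minimal under inclusion. It is an irreducible diagram with two roots. Replace $B$ and its two outgoing propagators by a single \emph{composite} covariance line. Its weight is the number of original covariance lines that it contains. No proper insertion is created, since it would give one in the original diagram. We repeat this until the diagram is irreducible.

By \eqref{Lc}, each original line is the sum of the singular line $C_0$ and a line $C'=C-C_0$. We also write $C'$ for any composite line.

\begin{lemma}\label{LEM:lines}
Every such line $C'$ of weight $m$ satisfies $|C'|\les_R\Ld^{-\dl m}|x|_*^{-4/5}$. Moreover,
\begin{equation}\label{Cprime}
|C'|\le O(\Ld^{3/4})\sum_{p\in\{\g+1/2,\,3\g\}}(\Ld|x|_*)^{-p}+O_R(\Ld^{-\dl})|x|_*^{-0.7}.
\end{equation}
\end{lemma}

\begin{proof}
For $C-C_0$, this is \eqref{Lc}. For composite lines we argue by induction. Such a line is $O_R(\sG*\check\sG*\sN)$, summed over the choices of singular and regular lines inside it. By Proposition \ref{PROP:pc}(ii) and Lemma \ref{LEM:cone}(ii), each nonexceptional term is $O_R(\Ld^{-\dl m}|x|_*^{-0.7})$.

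The exceptional term is $C_0^3$ with two propagators attached, and it has $m=3$. By \eqref{Lb}, $|G|\le O(1)\sG+O_R(1)\ind_\cC$. So this term is $O(\Ld^{-3\kk}|x|_*^{-3\g})+O_R(\Ld^{-3\kk})$, which satisfies both bounds.
\end{proof}

A minimal insertion whose free leaf is at the root reduces to one vertex with a loop. Any other minimal insertion reduces either to a diagram as in Proposition \ref{PROP:pc}(i), or to a \emph{sunset}: two vertices joined by a propagator and two covariance lines.

\begin{proposition}\label{PROP:Pi}
We have $\Pi=\mu+K+\Pi_1$, where $\Pi_1$ is dominated by a measure $\sP_1$ that does not depend on the admissible pair. There is a constant $R_0$, independent of $R$, such that
\[
\big\||K|+\sP_1\big\|_*\le R_0+O_R(\Ld^{-\dl}),\qquad \int y_0\,d\sP_1\les_R\Ld^{-\dl}.
\]
\end{proposition}

\begin{proof}
By Proposition \ref{PROP:K}, $|K|$ has mass $O(1)$ and spatial density $O(r^{-2})$. So $\||K|\|_*\les1$ by \eqref{crit}. Reduced diagrams with at least three vertices contribute $O_R(\Ld^{-\dl})$, by Proposition \ref{PROP:pc}(i).

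It remains to treat the sunsets. Those with two original lines add up to $18\,C^2G$, since there are $3\cdot3\cdot2$ of them. The others have at least one composite line. Write $G=G_0+D+G_1$, where $|G_1|\les_Rr^{-1}\ind_\cC$. The terms $18\,C_0^2(G_0+D)$ give $\mu+K$.

For the other terms we use Lemma \ref{LEM:C0}, Proposition \ref{PROP:K}(ii), and Lemma \ref{LEM:lines}. The spatial densities of their majorants are bounded as follows:
\begin{align*}
C_0C'G_0:&\quad O(r^{-3})\min\big(\Ld r,(\Ld r)^{-2\kk}\big)+O_R(\Ld^{-\dl})\,r^{-2.7-\g},\\
C_0C'(D+G_1):&\quad O_R(\Ld^{-\dl})\,r^{-2.8}\textstyle\int_0^1s^{-3\g}ds,\\
C'C'G:&\quad O_R(\Ld^{-\dl})\,r^{-2.6},\\
C_0^2G_1:&\quad O_R(\Ld^{-\dl})\,r^{-2-2\g}.
\end{align*}
The first line uses \eqref{Cb} and \eqref{Cprime}, and the last uses \eqref{Cc}. The very first term has mass $O(1)$. It is supported on $y_0=r$, so its first moment is $O(\Ld^{-2\kk})$. All the other powers of $r$ are integrable. We conclude by \eqref{crit}.
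\end{proof}

\subsection{Choice of the linear operator}
From now on $R=2R_0+1$, and we drop the subscript $R$.

\begin{proposition}\label{PROP:fix}
For every large $N$ and every continuous $\al_N$, there are an admissible pair $(M,Q)$ and a time $t_*\in(0,1]$ with the following properties.
\begin{itemize}
\item[(i)] $\cL+\Sigma=\Box-\tau^2\al_N(\tau t)$ on $[0,t_*]$.
\item[(ii)] Either $t_*=1$ or $|M(t_*)|=c_0$.
\item[(iii)] $Q=K+\Pi_1-\vartheta(t)$, where $\vartheta=(K+\Pi_1)1$.
\end{itemize}
\end{proposition}

\begin{proof}
Given an admissible pair, compute $\Pi$, $\theta$, and $\vartheta=(\Pi-\mu)1$. Set
\begin{gather*}
\widetilde Q=\Pi-\mu-\vartheta,\qquad \widetilde M=\max\big(-c_0,\min(c_0,I)\big),\\
I(t)=\int_0^t\big(\theta(s)-\vartheta(s)-|\mu|-\tau^2\al_N(\tau s)\big)\,ds .
\end{gather*}
Let $\sP_0=|K|+\sP_1$. Then $\widetilde Q$ is dominated by the fixed measure $\sP_0+|\sP_0|\dl_0$. By Proposition \ref{PROP:Pi}, this measure has norm at most $R$ for large $N$. So $(\widetilde M,\widetilde Q)$ is admissible.

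We show that this map has a fixed point. Here $N$ and $\al_N$ are fixed, and constants may depend on them. For two admissible pairs, set
\[
d(t)=\sup_{[0,t]}|M^{(1)}-M^{(2)}|+\sup_k\|Q^{(1)}_k-Q^{(2)}_k\|,
\]
where the operator norm is taken on bounded functions on $[0,t]$. Write the mode equations as in \eqref{sys}, with $(S_k+Q_k)\vp$ added to $p'$. Gronwall's inequality for $(\jb k\vp,p)$ shows that, up to time $t$, the two versions of $G_k$, $\vp_{0,k}$, and $\vp_{1,k}$ differ by $O(\int_0^td)$, uniformly in $k$.

The field $z$ has finitely many modes. So $\theta(t)$ and the symbol of $\Pi$ at time $t$ are finite sums of time integrals of products of these functions, taken at times at most $t$. The number of terms does not depend on $k$. Hence the images satisfy $\widetilde d(t)\les\int_0^td$, and the iterates starting from $(0,0)$ converge. Their functions $M$ are uniformly Lipschitz, and domination by a fixed measure passes to the limit. The limit is therefore an admissible fixed point.

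Let $t_*$ be the first time at which $|I|=c_0$, or $t_*=1$ if there is none. On $[0,t_*]$ we have $M=I$, and so
\[
\cL+\Sigma=\Box+M'+|\mu|+\vartheta-\theta=\Box-\tau^2\al_N(\tau t).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{THM:2}}\label{SEC:6}

\subsection{Setup}
We use the deterministic pair of Proposition \ref{PROP:fix}. On $[0,t_*]$, equation \eqref{U} reads
\begin{equation}\label{U2}
\cL U+U^3+\Sigma U=0 .
\end{equation}

Let $1\le j\le J$. Let $\psi(t,x)$ and $\vp=\phi(t)e^{ik\cdot x}$ be deterministic and bounded by $1$. The diagrams in Lemma \ref{LEM:cancel} have at least $2j$ covariance lines. We reduce them and apply Lemma \ref{LEM:lines} and Proposition \ref{PROP:pc}(ii). The powers of $|x|_*$ in that proposition have bounded averages over the torus. Hence
\begin{equation}\label{key}
\bigg\|\int_0^1\!\!\fint\psi\,\cL U_j\,dx\,dt\bigg\|_{L^2(\Omega)}+\bigg\|\int_0^1\!\!\fint\psi\,\cL\cT_j\vp\,dx\,dt\bigg\|_{L^2(\Omega)}\les\Ld^{-\dl j}.
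\end{equation}

\subsection{On the remainder}
Let $V=\sum_{j=0}^JU_j$.

\begin{proposition}\label{PROP:rem}
With probability $1-o(1)$, we have $\displaystyle\sup_{0\le t\le t_*}\Big|\fint\dt(U-V)\,dx\Big|\les N^{-5}$.
\end{proposition}

\begin{proof}
Let $\mathbb A$ be the Wiener algebra of the torus, normed by the $\ell^1$ norm of the Fourier coefficients. Put $Y=L^4([0,1];\mathbb A)$ and $Y'=L^{4/3}([0,1];\mathbb A)$. We claim that, with probability $1-o(1)$,
\begin{equation}\label{bounds}
\|U_j\|_Y+\|\cT_jG\|_{Y'\to Y}+\|\Sigma_j\|_{Y\to Y}\le N^8\Ld^{-\dl j},\qquad 0\le j\le J,
\end{equation}
where $\Sigma_0=0$.

By \eqref{La}, \eqref{key}, and \eqref{gauss}, each Fourier coefficient of $U_j(t)$ is $O(\Ld^{-\dl j})$ in $L^4(\Omega)$. There are $O(N^6)$ nonzero coefficients. In the same way,
\[
Z_k(t,t')=\big\|\cT_j\big[G_k(\cdot,t')e^{ik\cdot x}\big](t)\big\|_{\mathbb A}
\quad\text{satisfies}\quad\|Z_k(t,t')\|_{L^4(\Omega)}\les N^6\Ld^{-\dl j}\jb k^{-1}.
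\]
By H\"older's inequality, $\|\cT_jG\|_{Y'\to Y}^4\le\iint\sup_kZ_k^4\,dt\,dt'$. We bound the supremum by the sum and use $\sum_k\jb k^{-4}\les\tau^{-3}\le N^3$. This shows that the operator norm is $O(N^7\Ld^{-\dl j})$ in $L^4(\Omega)$.

A term of $\Sigma_j$ has total weight $j$. If it reduces to a loop, it is a covariance line evaluated at $x=0$. Such a line has $O(N^6)$ Fourier coefficients. Each is $O(1)$ if $j=1$, and $O(\Ld^{-\dl j})$ otherwise, by Lemma \ref{LEM:lines}. A sunset is dominated by a measure of mass $O(\Ld^{5/2-\dl(j-2)})$, since $|C_0|\les\Ld^{5/4}$ and $\int r^{-8/5}d\sG<\infty$. The other terms are covered by Proposition \ref{PROP:pc}(i). Thus $\|\Sigma_j\|\les N^7\Ld^{-\dl j}$. Now \eqref{bounds} follows from Markov's inequality.

Let $z^{\rm err}$ solve $\cL z^{\rm err}=0$ with the initial data of $U-z$. These data involve only $|n|\gtrsim N^2$, and $\chi$ is a Schwartz function. So, with probability $1-o(1)$, the data are $O(N^{-100})$ in $\mathbb A\times\mathbb A$, and $z^{\rm err}$ is $O(N^{-100})$ in $Y$. We work on the event where this and \eqref{bounds} hold.

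Set $W=3V^2+\Sigma=\sum_iW_i$ and $\mathcal G=\sum_{j=0}^J\cT_jG$. Then $\|W_i\|_{Y\to Y'}\les N^{17}\Ld^{-\dl i}$ and $\|\mathcal G\|_{Y'\to Y}\les N^8$. By \eqref{rec},
\begin{align*}
F&:=\cL V+V^3+\Sigma V=\sum_{a+b+c\ge J}U_aU_bU_c+\sum_{i+a>J}\Sigma_iU_a,\\
E&:=(\cL+W)\mathcal G-\mathrm{Id}=\sum_{j\le J,\ i+j>J}W_i\cT_jG .
\end{align*}
Since $\Ld^{-\dl J}\le N^{-60}$, we get $\|F\|_{Y'}+\|E\|_{Y'\to Y'}\les N^{-35}$.

Put $w=z^{\rm err}+\mathcal Gf$. Then $V+w$ has the same initial data as $U$, and it solves \eqref{U2} provided that
\[
f=-Ef-F-Wz^{\rm err}-3Vw^2-w^3 .
\]
The right-hand side is a contraction on the ball $\|f\|_{Y'}\le N^{-30}$. Its fixed point satisfies $\|w\|_Y\les N^{-22}$, and the equation then gives $\|\cL w\|_{Y'}\les N^{-5}$. By \eqref{La}, $w$ is bounded and $|\fint\dt w\,dx|\les N^{-5}$. Bounded solutions of \eqref{U} are unique, so $U=V+w$ on $[0,t_*]$.
\end{proof}

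\subsection{On the zero mode}
Write $\vp_0=\vp_{0,0}$ and $\vp_1=\vp_{1,0}$. These functions depend on $N$, and they are bounded in $C^1([0,1])$ by \eqref{La}.

\begin{lemma}\label{LEM:ode}
Suppose that $\sup_{[0,t_*]}|\vp_0'|\to0$ along a sequence $N\to\infty$. Along this sequence, $t_*=1$ eventually, and $\liminf\vp_1'(1)\ge1+A/6$.
\end{lemma}

\begin{proof}
By Proposition \ref{PROP:fix}(iii), $Q\vp(t)$ is the integral of $\vp(t-y_0)-\vp(t)$ against the kernel of $K+\Pi_1$. Propositions \ref{PROP:K}(iii) and \ref{PROP:Pi} therefore give, uniformly in $t$ and in $\vp$ bounded in $C^1$,
\[
Q\vp(t)=A\int_0^t\big(\vp(t)-\vp(s)\big)ds+o(1)=A\int_0^ts\,\vp'(s)\,ds+o(1).
\]
Also $\|S\vp\|_{L^1}=o(1)$, by Proposition \ref{PROP:K}(i). Integrating the equation $\vp''+M'\vp=S\vp+Q\vp$, we find for $\vp=\vp_0,\vp_1$ that
\begin{equation}\label{ode}
\vp'(t)-\vp'(0)+M(t)\vp(t)-\int_0^tM\vp'\,ds=A\int_0^t(t-s)\,s\,\vp'(s)\,ds+o(1).
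\end{equation}

Take $\vp=\vp_0$. By assumption, $\vp_0'\to0$ and $\vp_0\to1$ uniformly on $[0,t_*]$. So \eqref{ode} gives $\sup_{[0,t_*]}|M|\to0$. By Proposition \ref{PROP:fix}(ii), $t_*=1$ for large $N$.

Now take $\vp=\vp_1$. By \eqref{ode} and Gronwall's inequality, $\vp_1'$ converges uniformly to the solution of
\[
y(t)=1+A\int_0^t(t-s)\,s\,y(s)\,ds .
\]
This is the Airy equation $y''=Aty$. Iteration shows that $y(t)\ge1+At^3/6$.
\end{proof}

\subsection{End of the proof}
For a deterministic time $t\in[0,t_*]$, set
\[
P(t)=\fint\dt V(t,x)\,dx,\qquad X(t)=\fint_{\T^3}(\dt u_N)(\tau t,x)\,dx .
\]
By Proposition \ref{PROP:rem} and $\tau\ge N^{-1}$, we have $X(t)=\tau^{-2}P(t)+o(1)$ in probability.

The random variable $P(t)$ is a polynomial in the Gaussians. By \eqref{z} and \eqref{rec}, $\partial_{g_0}U_j=\tau\cT_j\vp_0$ and $\partial_{h_0}U_j=\tau^2\cT_j\vp_1$. We apply \eqref{key} with the bounded test function $\psi(t')=\dt G_k(t,t')|_{k=0}$. This gives, in $L^2(\Omega)$,
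\[
\partial_{g_0}P(t)=\tau\big(\vp_0'(t)+O(\Ld^{-\dl})\big),\qquad
\partial_{h_0}P(t)=\tau^2\big(\vp_1'(t)+O(\Ld^{-\dl})\big).
\]
By the Poincar\'e inequality in \eqref{gauss}, it follows that
\begin{equation}\label{resp}
\tau X(t)=\vp_0'(t)\,g_0+\eta_0+o(1),\qquad X(t)=\vp_1'(t)\,h_0+\eta_1+o(1)
\end{equation}
in probability, uniformly in $t$. Here $\eta_0$ is independent of $g_0$, and $\eta_1$ is independent of $h_0$.

Fix $L\ge1$, and let
\[
p=\limsup_{N\to\infty}\ \PP\Big(\sup_{0\le t\le T_N}\Big|\fint_{\T^3}\dt u_N(t,x)\,dx\Big|\le L\Big).
\]
We must show that $p=0$. Choose a sequence along which the probability tends to $p$. By the assumption on $T_N$, we have $\tau\le T_N$ for large $N$. After passing to a subsequence, one of two cases occurs.

\smallskip\noindent\emph{Case 1: there are $c>0$ and times $t_N\le t_*$ with $|\vp_0'(t_N)|\ge c$.}
By the first identity in \eqref{resp}, outside an event of probability $o(1)$, the inequality $|X(t_N)|\le L$ forces $g_0$ into an interval of length $o(1)$. This interval is independent of $g_0$. Hence $p=0$.

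\smallskip\noindent\emph{Case 2: $\sup_{[0,t_*]}|\vp_0'|\to0$.}
By Lemma \ref{LEM:ode}, we have $t_*=1$ and $\vp_1'(1)\ge A/6$ for large $N$. The second identity in \eqref{resp} gives
\[
p\le\limsup_{N\to\infty}\ \PP\big(|\vp_1'(1)h_0+\eta_1|\le2L\big)\le\frac{24L}{A_0\ld^4}.
\]

In both cases $p\le24L/(A_0\ld^4)$. Neither $p$ nor $A_0$ depends on $\ld$. Letting $\ld\to\infty$ gives $p=0$, which proves Theorem \ref{THM:2}.\qed

\end{document}
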